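\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Q}{\mathcal Q}

\begin{document}
\title[A sharp conjugate radius sphere theorem]{A sharp conjugate radius sphere theorem for four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed simply connected Riemannian four-manifold with scalar curvature at least $12$ and conjugate radius at least $\pi/\sqrt2$ is homeomorphic to $S^4$ or isometric to the Fubini--Study $\CP^2$. The underlying sharp inequality holds on every complete oriented four-manifold with nonzero intersection form. We also prove Shen's conjecture $\conj(M,g)<\pi$ for open four-manifolds with Ricci curvature bounded below, with no assumption on volume growth.
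\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

By a theorem of Green \cite{Green}, a closed $n$-manifold with $\Scal_g\ge n(n-1)$ has conjugate radius at most $\pi$, and only metrics of constant curvature one attain this value. It is natural to expect a smaller bound when the manifold is not covered by a sphere. For open manifolds, Shen \cite{Shen} conjectured that $\conj(M,g)<\pi$, and Gromov \cite[1.A]{Gromov} conjectured the bound $\pi\sqrt{(n-2)/n}$ of the round cylinder. For closed manifolds, Gromov asked whether compact irreducible symmetric metrics maximize the product of $\inf\Scal$ with the square of the injectivity radius or of the conjugate radius \cite[Section~1.1, Question~(III)]{Gromov}. Richard \cite{Richard} asked whether an injectivity radius close to $\pi$ forces the manifold to be a sphere. The best nonspherical four-dimensional examples in his list are $\CP^2$ and $S^3\times S^1$, which are tied at $\pi/\sqrt2$.

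For closed manifolds, Tuschmann and Wiemeler \cite{TW} proved sphere theorems under additional Ricci curvature and volume bounds. Richard \cite{Richard} improved the injectivity radius bound for most three-manifolds and for $S^2\times T^{n-2}$ with $n\le7$, and Gromov \cite{Gromov} obtained bounds under an upper bound on sectional curvature. For open manifolds, the inequality $\conj(M,g)\le\pi$ is known under hypotheses that restrict the size of $M$ at infinity \cite{Shen,Zhu,Kwong}, the most general being that the bottom of the spectrum is zero \cite{GeZhang}. Ge and Li \cite{GeLi} proved Shen's conjecture in dimension three. Gromov's bound for open manifolds was proved by C.~Li \cite{CLi} when $\Ric\ge0$, and R.~Li \cite{RLi} proved its analogue for bi-Ricci curvature in dimension four.

All manifolds in our theorems are smooth, connected and without boundary. We write $\conj(M,g)\in[0,\infty]$ for the infimum of the lengths of geodesic segments whose endpoints are conjugate. Our main estimate is the following.

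\begin{theorem}\label{thm:main}
Let $(M^4,g)$ be complete and oriented, with $\Scal_g\ge12$. If the intersection form on $H_2(M;\R)$ is not identically zero, then
\[
\conj(M,g)\le\frac{\pi}{\sqrt2}.
\]
Equality holds if and only if $(M,g)$ is isometric to $\CP^2$ with the Fubini--Study metric of scalar curvature $12$.
\end{theorem}

For closed $M$ the topological hypothesis means $b_2(M)>0$. Since the injectivity and conjugate radii of the Fubini--Study metric agree, Theorem~\ref{thm:main} answers Gromov's question for $\CP^2$, for both radii and with uniqueness up to scale. We know of no earlier affirmative case outside constant curvature. The theorem also proves Gromov's sharp bound for all open oriented four-manifolds with nonzero intersection form. It leads to a sphere theorem.

\begin{theorem}\label{thm:sphere}
Let $(M^4,g)$ be closed, with $\Scal_g\ge12$.
\begin{enumerate}
\item If $\pi_1(M)$ is finite and $\conj(M,g)\ge\pi/\sqrt2$, then either the universal cover of $M$ is homeomorphic to $S^4$, or $(M,g)$ is isometric to the Fubini--Study $\CP^2$ of scalar curvature $12$.
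\item If $\conj(M,g)>\pi\sqrt{3/5}$, then $\pi_1(M)$ has order at most two and the universal cover of $M$ is homeomorphic to $S^4$.
\end{enumerate}
\end{theorem}

The constant in (1) is optimal. Under the stronger assumption $\sec_g\le2$, the isotropic curvature is nonnegative and the classification is known; see \cite{CostaRibeiro}. A lower bound on the conjugate radius, in contrast, gives no pointwise upper bound on curvature. Part (2) rests on our result for open manifolds.

\begin{theorem}\label{thm:open}
Let $(M^4,g)$ be complete and noncompact, with $\Scal_g\ge12$ and with Ricci curvature bounded below. Then $\conj(M,g)<\pi$. If the universal cover of $M$ has infinite volume, then
\[
\conj(M,g)\le\pi\sqrt{3/5}.
\]
\end{theorem}

The lower Ricci bound may be any negative number, and exponential volume growth is allowed. We have not been able to remove this hypothesis, although Remark~\ref{rem:growth} weakens it. We also do not reach the conjectured constant $\pi/\sqrt2\approx0.707\pi$ in Theorem~\ref{thm:open}, where ours is $\pi\sqrt{3/5}\approx0.775\pi$.

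Green's proof averages the index form of the fields $\sin(\pi t/a)E(t)$, with $E$ parallel, over all geodesic segments of length $a$. We replace $E$ by the contraction of a two-form $\omega$ with the velocity. This introduces the derivative of $\omega$ and the full curvature tensor, and the hypotheses control neither. For closed self-dual forms the two contributions cancel exactly after integration, and only the scalar curvature remains. A second cancellation, special to dimension four, gives a spectral gap on one-forms. To prove Theorem~\ref{thm:open}, we play this gap against the existence of necks of bounded diameter, which we obtain from $\mu$-bubbles and the lifting argument of Ge and Li.

\section{Proof}\label{sec:proof}

Except in the proofs of Theorems~\ref{thm:sphere} and~\ref{thm:open}, where we pass to the universal cover, $(M^4,g)$ is complete and oriented. Homology has real coefficients unless stated otherwise, and $\Delta=\operatorname{div}\nabla$. In an orthonormal frame, $R_{1212}$ is a sectional curvature, so that
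\[
\Ric_{jq}=R_{ijiq},\qquad [\nabla_p,\nabla_i]\alpha_j=R_{pijq}\alpha_q.
\]
We write $\|T\|^2$ for the sum of the squares of all components of a tensor. The usual norm of a $k$-form is given by $|\omega|^2=\|\omega\|^2/k!$. Fix $o\in M$ and functions $\eta_j\in C_c^\infty(M)$ with $\eta_j=1$ on $B(o,j)$ and $|\nabla\eta_j|\le1/j$.

Let $SM$ be the unit tangent bundle, and let $\Av$ denote the average over a fiber. Then
\begin{equation}\label{eq:moments}
\Av(v_iv_j)=\frac{\delta_{ij}}4,\qquad
\Av(v_iv_jv_pv_q)=\frac{\delta_{ij}\delta_{pq}+\delta_{ip}\delta_{jq}+\delta_{iq}\delta_{jp}}{24}.
\end{equation}
We normalize the Liouville measure by $\int_{SM}=\int_M\Av$. The Jacobi operator $R_v$ is defined by $\langle R_vz,z\rangle=R(v,z,v,z)$, and $X$ denotes covariant differentiation along the geodesic flow.

Let $F$ be either the trivial line bundle or $TM$. A \emph{test field} is a smooth family of linear maps $A(v):F_x\to v^\perp\subset T_xM$, indexed by $x\in M$ and $v\in S_xM$. For a finite number $a$ with $0<a\le\conj(M,g)$, set
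\[
\kappa=\frac{\pi^2}{a^2},\qquad
\Q(A)=\int_{SM}\bigl(\kappa\|A\|^2+\|XA\|^2-\tr(A^*R_vA)\bigr).
\]
The first lemma is Green's averaging argument, applied to a general test field.

\begin{lemma}\label{lem:average}
Every compactly supported test field satisfies $\Q(A)\ge0$. If $A$ is any test field with $\Q(\eta_jA)\to0$, then
\[
XA=0\quad\text{and}\quad R_vA=\kappa A\qquad\text{on }SM.
\]
\end{lemma}

\begin{proof}
Given $v\in SM$, let $\gamma:[0,a]\to M$ be the geodesic with $\gamma'(0)=v$, and let $(e_m)$ be a parallel orthonormal frame of $F$ along $\gamma$. Put
\[
V_m(t)=\sin(\pi t/a)\,A(\gamma'(t))e_m(t),\qquad I_A(v)=\sum_mI(V_m,V_m),
\]
where $I$ is the index form of $\gamma$. No time in $(0,a)$ is conjugate to $0$, so $I$ is positive semidefinite on fields vanishing at both endpoints. Thus $I_A$ is a nonnegative continuous function on $SM$. If $A$ has compact support, expand $I_A$ and use the invariance of the Liouville measure under the geodesic flow. The cross term carries the factor $\int_0^a\sin(2\pi t/a)\,dt=0$, and we obtain
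\[
\int_{SM}I_A=\frac a2\,\Q(A).
\]
This proves the first assertion.

On any compact subset of $SM$ we have $I_{\eta_jA}=I_A$ for all large $j$. Hence $\Q(\eta_jA)\to0$ forces $I_A\equiv0$. Each $V_m$ then lies in the kernel of $I$ and is a Jacobi field, so that
\[
\sin(\pi t/a)\,(X^2A+R_{\gamma'}A-\kappa A)+\frac{2\pi}a\cos(\pi t/a)\,XA=0
\]
along every geodesic. Taking $t=0$ gives $XA=0$ on all of $SM$. Therefore $X^2A=0$, and taking $t=a/2$ gives $R_vA=\kappa A$.
\end{proof}

For a two-form $\omega$, define a test field by $Z_\omega(v)=(\iota_v\omega)^\sharp\in v^\perp$. The next identity is the key to Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:two-forms}
Every compactly supported smooth self-dual two-form $\omega$ satisfies
\begin{equation}\label{eq:two-forms}
12\,\Q(Z_\omega)=\int_M\bigl(3|d\omega|^2-(\Scal_g-6\kappa)|\omega|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
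Write $Z=Z_\omega$, so that $Z_j=v_i\omega_{ij}$ and $(XZ)_j=v_pv_i\nabla_p\omega_{ij}$. Set
\[
T=\nabla_p\omega_{ij}\nabla_i\omega_{pj},\qquad
C_1=\Ric_{jq}\omega_{ij}\omega_{iq},\qquad
C_2=R_{ijpq}\omega_{ij}\omega_{pq}.
\]
The first Bianchi identity gives
\begin{equation}\label{eq:bianchi}
R_{pjiq}\omega_{ij}\omega_{pq}=\tfrac12C_2.
\end{equation}
By \eqref{eq:moments} and \eqref{eq:bianchi},
\begin{align}
24\Av|Z|^2&=6\|\omega\|^2,\notag\\
24\Av\langle R_vZ,Z\rangle&=C_1+\tfrac32C_2,\label{eq:curv}\\
24\Av|XZ|^2&=\|\nabla\omega\|^2+T+|d^*\omega|^2.\notag
\end{align}
Squaring $(d\omega)_{pij}=\nabla_p\omega_{ij}+\nabla_i\omega_{jp}+\nabla_j\omega_{pi}$ gives $6|d\omega|^2=3\|\nabla\omega\|^2-6T$. Hence
\begin{equation}\label{eq:kinetic}
24\Av|XZ|^2=3T+2|d\omega|^2+|d^*\omega|^2.
\end{equation}
The Ricci identity and \eqref{eq:bianchi} yield
\[
\omega_{ij}[\nabla_p,\nabla_i]\omega_{pj}
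=\omega_{ij}\bigl(\Ric_{iq}\omega_{qj}+R_{pijq}\omega_{pq}\bigr)=C_1-\tfrac12C_2.
\]
Integrating by parts twice, we find
\begin{equation}\label{eq:parts}
\int_MT=\int_M\bigl(|d^*\omega|^2-C_1+\tfrac12C_2\bigr).
\end{equation}
When \eqref{eq:parts} is inserted into \eqref{eq:kinetic} and \eqref{eq:curv} is subtracted, the terms in $C_2$ cancel:
\[
24\,\Q(Z)=\int_M\bigl(6\kappa\|\omega\|^2+2|d\omega|^2+4|d^*\omega|^2-4C_1\bigr).
\]

We now use self-duality. At each point, $\omega$ is a multiple of $e^1\wedge e^2+e^3\wedge e^4$ in a suitable frame. Thus $\omega_{ij}\omega_{iq}=\frac14\|\omega\|^2\delta_{jq}$ and $4C_1=\Scal_g\|\omega\|^2$. Moreover $|d^*\omega|=|d{*\omega}|=|d\omega|$. Since $\|\omega\|^2=2|\omega|^2$, identity \eqref{eq:two-forms} follows.
\end{proof}

For a one-form $\alpha$, let $A_\alpha(v)$ be the skew endomorphism corresponding to the two-form $*(v^\flat\wedge\alpha)$. Its image lies in $v^\perp$, so it is a test field with $F=TM$.

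\begin{lemma}\label{lem:one-forms}
Every compactly supported smooth one-form $\alpha$ satisfies
\begin{equation}\label{eq:one-forms}
24\,\Q(A_\alpha)=\int_M\bigl(10|d\alpha|^2+6|d^*\alpha|^2-(5\Scal_g-36\kappa)|\alpha|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Identify $\alpha$ with a vector field, and put $A=A_\alpha$ and $\alpha^\perp=\alpha-\alpha(v)v$. Where $\alpha^\perp\ne0$, the map $A(v)$ kills $v$ and $\alpha$, and acts on their orthogonal complement as $|\alpha^\perp|$ times a rotation. Also, $XA$ corresponds to $*(v^\flat\wedge\nabla_v\alpha)$. Consequently
\begin{gather*}
\|A\|^2=2|\alpha^\perp|^2,\qquad
\|XA\|^2=2|\nabla_v\alpha|^2-2\langle\nabla_v\alpha,v\rangle^2,\\
\tr(A^*R_vA)=|\alpha^\perp|^2\Ric(v,v)-R(v,\alpha,v,\alpha).
\end{gather*}
Put $T=\nabla_i\alpha_j\nabla_j\alpha_i$, so that $\|\nabla\alpha\|^2=T+|d\alpha|^2$. By \eqref{eq:moments},
\begin{align*}
24\Av\|A\|^2&=36|\alpha|^2,\\
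24\Av\tr(A^*R_vA)&=5\Scal_g|\alpha|^2-8\Ric(\alpha,\alpha),\\
24\Av\|XA\|^2&=10\|\nabla\alpha\|^2-2T-2|d^*\alpha|^2
=10|d\alpha|^2+8T-2|d^*\alpha|^2.
\end{align*}
Integration by parts gives $\int_MT=\int_M(|d^*\alpha|^2-\Ric(\alpha,\alpha))$. The Ricci terms cancel, and \eqref{eq:one-forms} follows.
\end{proof}

\begin{remark}\label{rem:credit}
C.~Li \cite{CLi} also tests the averaged index form on directions orthogonal to both the velocity and a given vector field. His inequality contains a gradient term, which he controls using $\Ric\ge0$. The point of Lemma~\ref{lem:one-forms} is that in dimension four the field can be chosen so that no Ricci assumption is needed. Spherical averages of the Jacobi operator are used in the Bochner technique under pointwise curvature hypotheses in \cite{LMP}.

On a closed manifold, \eqref{eq:one-forms} gives the Lichnerowicz-type estimate
\[
\lambda_1(M,g)\ge\frac56\min\Scal_g-\frac{6\pi^2}{\conj(M,g)^2},
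\]
which is an equality on the round $S^4$.
\end{remark}

The remaining lemmas are needed only for Theorem~\ref{thm:sphere}(2) and Theorem~\ref{thm:open}.

\begin{lemma}\label{lem:gap}
Suppose that $\Scal_g\ge12$, that $\vol M=\infty$, and that $\lambda:=10-6\kappa$ is positive. Then every harmonic function of finite Dirichlet energy is constant, and
\begin{equation}\label{eq:poincare}
\int_M|\nabla f|^2\ge\lambda\int_Mf^2\qquad\text{for all }f\in W^{1,2}(M).
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:average} and~\ref{lem:one-forms}, compactly supported one-forms satisfy
\begin{equation}\label{eq:gap}
6\lambda\int_M|\alpha|^2\le\int_M\bigl(10|d\alpha|^2+6|d^*\alpha|^2\bigr).
\end{equation}
If $u$ is harmonic, the choice $\alpha=\eta_j\,du$ gives $6\lambda\int\eta_j^2|du|^2\le10j^{-2}\int|du|^2$. This proves the first assertion.

The choice $\alpha=df$ gives $\int(\Delta f)^2\ge-\lambda\int f\Delta f$ for $f\in C_c^\infty(M)$. Since $\Delta$ is essentially self-adjoint on this space \cite{Strichartz}, the inequality holds on the whole domain of $\Delta$. Hence the spectrum of $-\Delta$ does not meet $(0,\lambda)$. If $0$ belonged to the spectrum, it would be isolated and thus an eigenvalue. An eigenfunction would be a nonzero constant in $L^2$, which is impossible in infinite volume. This proves \eqref{eq:poincare}.
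\end{proof}

For a smooth function $h$ on a Riemannian manifold $Y$, consider the weighted scalar curvature
\[
P(Y,h)=\Scal_Y-2\Delta_Yh-|\nabla h|^2.
\]
Let $S\subset Y$ be a compact connected hypersurface, possibly with boundary, with unit normal $\nu$, second fundamental form $B$ and mean curvature $H=\operatorname{div}_S\nu$. Given a function $\mu$ defined near $S$, we call $S$ \emph{$(h,\mu)$-stable} if $H+\partial_\nu h=\mu$ and the operator
\[
L\varphi=-\Delta_S\varphi-\langle\nabla_Sh,\nabla_S\varphi\rangle
-\bigl(\|B\|^2+\Ric_Y(\nu,\nu)-\nabla^2h(\nu,\nu)+\partial_\nu\mu\bigr)\varphi
\]
is nonnegative on $L^2(S,e^h)$, with Dirichlet conditions on $\partial S$. These are the first and second variation conditions for the functional $\int_{\partial W}e^h-\int_W\mu e^h$; see \cite[Section~3]{ChodoshLi}. The following is a standard form of Schoen--Yau descent.

\begin{lemma}\label{lem:descent}
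If $S$ is $(h,\mu)$-stable, there is a smooth function $h_S$ on the interior of $S$ such that
\[
P(S,h_S)\ge P(Y,h)+\mu^2-2|\nabla\mu|.
\]
\end{lemma}

\begin{proof}
Let $\varphi>0$ be a first eigenfunction of $L$, and set $h_S=h+\log\varphi$ and $G=\Ric_Y(\nu,\nu)-\nabla^2h(\nu,\nu)$. The Gauss equation and the formula $\Delta_Yh=\Delta_Sh+H\partial_\nu h+\nabla^2h(\nu,\nu)$ give
\[
P(Y,h)=P(S,h|_S)+2G+\|B\|^2-\mu^2.
\]
On the other hand, $L\varphi\ge0$ implies
\begin{align*}
P(S,h_S)&=P(S,h|_S)-\frac2\varphi\bigl(\Delta_S\varphi+\langle\nabla_Sh,\nabla_S\varphi\rangle\bigr)+|\nabla_S\log\varphi|^2\\
&\ge P(S,h|_S)+2G+2\|B\|^2+2\partial_\nu\mu.
\end{align*}
Subtracting the first formula from the second proves the lemma.
\end{proof}

The next lemma is the contraction lemma of Ge and Li \cite{GeLi}, adapted to the weighted curvature $P$. Like theirs, it rests on the radius estimate of Schoen and Yau \cite{SchoenYau}.

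\begin{lemma}\label{lem:contraction}
Suppose that $\conj(M,g)>2$. Let $S\subset M$ be an embedded two-sphere with $P(S,h)\ge10$ for some smooth $h$. Then $S$ is null-homotopic in $B(x,2)$ for every $x\in S$.
\end{lemma}

\begin{proof}
The map $\exp_x$ is a local diffeomorphism on the open ball of radius $2$ in $T_xM$. Let $\widehat S$ be the preimage of $S$ in this ball, with the metric and the function $h$ pulled back. Pick a regular value $r\in(2\pi/\sqrt{10},2)$ of the norm on $\widehat S\setminus\{0\}$. The component $\Omega$ of $\widehat S\cap\{|w|\le r\}$ through $0$ is a compact surface.

Suppose that $\partial\Omega\ne\varnothing$. Take a curve in $\Omega$ from $0$ to $\partial\Omega$ that minimizes $\int e^h\,ds$. It is a smooth embedded arc, meets $\partial\Omega$ only at its endpoint, and is $(h,0)$-stable. By the Gauss lemma, its length $\ell$ is at least $r$. Lemma~\ref{lem:descent} provides a function $f$ on $(0,\ell)$ with $-2f''-(f')^2\ge10$. The positive function $y=e^{f/2}$ then satisfies $-4y''\ge10y$, and Sturm comparison gives $\ell\le2\pi/\sqrt{10}<r$. This is a contradiction.

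Hence $\Omega$ is a closed surface, and $\exp_x:\Omega\to S$ is a covering of a sphere, so it is a diffeomorphism. Contract $\Omega$ radially in $T_xM$ and apply $\exp_x$ to obtain the null-homotopy.
\end{proof}

We next fill loops near themselves, using the two-step slicing of \cite{ChodoshLi,CLL}.

\begin{lemma}\label{lem:filling}
Suppose that $M$ is simply connected, $\Scal_g\ge12$ and $\conj(M,g)>2$. Then every piecewise smooth loop $c$ is null-homologous in $\{d(\cdot,c)<22\}$.
\end{lemma}

\begin{proof}
By \cite{GreeneWu} there is a smooth function $\rho$ with $|\rho-d(\cdot,c)|<1$ and $|\nabla\rho|\le2$. For a regular value $\tau\in(20,21)$, the compact domain $N=\{\rho\le\tau\}$ lies in $\{d(\cdot,c)<22\}$. Assume that $[c]\ne0$ in $H_1(N)$.

Let $N'$ be the double of $N$, or $N$ itself if $\partial N=\varnothing$. Give $N'$ a smooth metric that agrees with $g$ on the subset $\{\rho\le20\}$ of the first copy of $N$. Since $N'$ retracts onto $N$, we have $[c]\ne0$ in $H_1(N')$. By Poincar\'e duality, some class in $H_3(N';\mathbb Z)$ has nonzero intersection number with $c$. A mass-minimizing representative of this class is an integer combination of smooth, closed, embedded, oriented, stable minimal hypersurfaces. Choose a connected one, $Y$, with $Y\cdot c\ne0$. By Lemma~\ref{lem:descent}, there is a smooth function $h$ on $Y$ with
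\[
P(Y,h)\ge12\qquad\text{on }Y_0:=Y\cap\{\rho<20\}\subset M.
\]

Choose $b\in(10,11)$ such that $b$ and $b\pm5$ are regular values of $\rho|_{Y_0}$. On the band $Y_0\cap\{|\rho-b|<5\}$, set
\[
\mu=-\frac{2\pi}5\tan\frac{\pi(\rho-b)}{10}.
\]
Then $\mu^2-2|\nabla\mu|\ge-4\pi^2/25>-2$. Put $W_0=Y_0\cap\{\rho\le b\}$, and minimize
\[
\int_{\partial W}e^h-\int_{Y_0}(\mathbf 1_W-\mathbf 1_{W_0})\,\mu e^h
\]
among sets $W\subset Y_0$ of finite perimeter that agree with $W_0$ outside a compact subset of the band. Since $\mu\to\pm\infty$ as $\rho\to b\mp5$, a minimizer exists and has smooth boundary inside the band \cite[Section~3]{ChodoshLi}. We allow the band to be disconnected and $\partial W$ to be empty. Thus $W$ is a compact oriented three-manifold in $M$ that contains $Y_0\cap\{\rho\le5\}$.

Each component $S$ of $\partial W$ is $(h,\mu)$-stable, so $P(S,h_S)\ge10$ by Lemma~\ref{lem:descent}. Integrating over $S$ gives $\chi(S)>0$. As $S$ is orientable, it is a sphere. Its distance from $c$ exceeds $4$, so by Lemma~\ref{lem:contraction} it bounds a singular three-chain disjoint from $c$. Adding these chains to $W$ with the appropriate signs produces a three-cycle in $M$ whose intersection number with $c$ is $Y\cdot c\ne0$. This is impossible, because $c$ is null-homotopic in $M$.
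\end{proof}

Bounded fillings of loops give bounded necks, by an argument that goes back to Gromov and Lawson \cite[Section~10]{GromovLawson}. From now on, $r=d(o,\cdot)$.

\begin{lemma}\label{lem:necks}
Under the hypotheses of Lemma~\ref{lem:filling}, let $t>0$ and let $E$ be a component of $\{r>t\}$. Then $E\cap\{r\le t+1\}$ has diameter at most $186$ in $M$.
\end{lemma}

\begin{proof}
Move two points of this set toward $o$ along minimizing geodesics until they reach the level $r=t$. This gives points $x,y$ that are joined by a piecewise smooth path $\sigma$ in $\{r\ge t\}$. It suffices to show that $d(x,y)\le184$.

Let $\gamma_x,\gamma_y:[0,t]\to M$ be minimizing geodesics from $o$ to $x$ and $y$, and let $c$ be the loop formed by $\gamma_x$, $\sigma$ and $\gamma_y$. Suppose that $d(y,\gamma_x)>92$, so that in particular $t>92$. The map
\[
\Phi=(r,d(\cdot,\gamma_x)):M\to\R^2
\]
is $1$-Lipschitz for the maximum norm. Put $q=(t-23,23)$. The second coordinate of $\Phi$ vanishes on $\gamma_x$, and the first is at least $t$ on $\sigma$. At $\gamma_y(s)$ the first coordinate is $s$, and the second exceeds $46$ whenever $s\ge t-46$. Hence $\Phi(c)$ stays at distance at least $23$ from $q$, and $\Phi$ maps $\{d(\cdot,c)<22\}$ into $\R^2\setminus\{q\}$. The loop $\Phi\circ c$ crosses the upward vertical ray from $q$ exactly once, at $\Phi(\gamma_y(t-23))$. Its winding number about $q$ is therefore $\pm1$, which contradicts Lemma~\ref{lem:filling}.

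Thus $d(y,\gamma_x(s))\le92$ for some $s$. Then $t-s\le92$, and $d(x,y)\le184$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Fubini--Study metric of scalar curvature $12$ has holomorphic sectional curvature $2$ and conjugate radius $\pi/\sqrt2$. It is therefore enough to show that $\conj(M,g)\ge\pi/\sqrt2$ forces $(M,g)$ to be this manifold. Take $a=\pi/\sqrt2$, so that $\kappa=2$.

By Poincar\'e duality, there are closed compactly supported two-forms $\beta,\beta'$ with $\int\beta\wedge\beta'\ne0$. Let $\omega_0$ be the component of $\beta$ orthogonal to the $L^2$ closure of $d\Omega_c^1(M)$. It is weakly closed and coclosed, hence smooth. It is nonzero because $\int\omega_0\wedge\beta'=\int\beta\wedge\beta'$. The forms $\omega_0\pm*\omega_0$ are closed, and at least one is nonzero. After reversing the orientation if necessary, we have a nonzero closed self-dual form $\omega\in L^2$.

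Since $\Scal_g\ge6\kappa$, Lemmas~\ref{lem:average} and~\ref{lem:two-forms} give
\[
0\le12\,\Q(\eta_jZ_\omega)\le3\int_M|d\eta_j\wedge\omega|^2\longrightarrow0.
\]
By Lemma~\ref{lem:average}, $XZ_\omega=0$ and $R_vZ_\omega=2Z_\omega$. The first equation says that $\nabla_p\omega_{ij}$ is skew in $p,i$. It is then totally skew and equals $\frac13(d\omega)_{pij}=0$. Thus $\omega$ is parallel, and a constant multiple of it is the K\"ahler form of a parallel orthogonal complex structure $J$. The second equation now reads $R_v(Jv)=2Jv$, so the holomorphic sectional curvature is identically $2$. The sectional curvatures then lie in $[\frac12,2]$, so $M$ is compact and simply connected by the theorems of Myers and Synge. Hence $(M,g)$ is the Fubini--Study $\CP^2$ \cite[Chapter~IX, Section~7]{KN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Passing to the universal cover preserves the hypotheses and the conjugate radius, so we assume that $M$ is simply connected.

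Suppose first that $\vol M<\infty$. This case is contained in \cite{Kwong,GeZhang}, and it also follows quickly from Lemma~\ref{lem:average}. If $\conj(M,g)\ge\pi$, take $a=\pi$ and let $\Pi(v)$ be the orthogonal projection onto $v^\perp$. Then
\[
0\le4\,\Q(\eta_j\Pi)=\int_M\bigl(3|\nabla\eta_j|^2-(\Scal_g-12)\eta_j^2\bigr)\le\frac{3\vol M}{j^2}.
\]
Hence $R_v\Pi=\Pi$, so the sectional curvature is identically $1$. This contradicts noncompactness, and therefore $\conj(M,g)<\pi$.

Now suppose that $\vol M=\infty$ and $\conj(M,g)>\pi\sqrt{3/5}$. Choose a finite $a$ with $\pi\sqrt{3/5}<a\le\conj(M,g)$. Then $\lambda=10-6\kappa>0$ and $a>2$, so Lemmas~\ref{lem:gap} and~\ref{lem:necks} apply.

Fix $t>0$. Only finitely many components of $\{r>t\}$ meet the compact set $\{r=t+1\}$, and the others lie in $B(o,t+1)$. Hence some component $E$ has infinite volume. Let $\psi$ equal $\min(r-t,1)$ on $E$ and $0$ elsewhere. This function is $1$-Lipschitz, and its gradient vanishes almost everywhere outside
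\[
N_t:=E\cap\{r\le t+1\}.
\]
By \eqref{eq:poincare}, the functional $f\mapsto\int|\nabla(\psi+f)|^2$ attains its minimum on $W^{1,2}(M)$. For the minimizer $f$, the function $\psi+f$ is harmonic with finite energy, so it is constant by Lemma~\ref{lem:gap}. Since $f\in L^2$ and $\psi=1$ on a set of infinite volume, this constant is $1$. Thus $1-\psi=f\in W^{1,2}(M)$, and \eqref{eq:poincare} gives
\begin{equation}\label{eq:neck-volume}
\lambda\vol B(o,t)\le\lambda\int_M(1-\psi)^2\le\int_M|\nabla\psi|^2\le\vol N_t.
\end{equation}
By Lemma~\ref{lem:necks}, $N_t$ lies in a ball of radius $187$. The lower Ricci bound and Bishop's theorem therefore bound $\vol N_t$ independently of $t$. Letting $t\to\infty$ in \eqref{eq:neck-volume} contradicts $\vol M=\infty$.
\end{proof}

\begin{remark}\label{rem:growth}
The Ricci bound enters only in the last step. Since $N_t\subset\{t<r\le t+1\}$, inequality \eqref{eq:neck-volume} shows that $\vol B(o,t)$, and hence $\vol N_t$, grows at least exponentially. If $\Ric\ge-K(t)$ on $B(o,t)$ with $K(t)=o(t^2)$, then the same holds on the universal cover, and Bishop's theorem gives $\vol N_t\le e^{o(t)}$. Theorem~\ref{thm:open} therefore remains true under this weaker hypothesis.
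\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $\widetilde M$ be the universal cover. In case (1), it is closed. If $b_2(\widetilde M)=0$, then $\widetilde M$ is a homotopy sphere, because the second integral homology of a closed simply connected four-manifold is free. By Freedman's theorem \cite{Freedman}, it is homeomorphic to $S^4$. If $b_2(\widetilde M)>0$, Theorem~\ref{thm:main} identifies $\widetilde M$ with the Fubini--Study $\CP^2$. Every self-map of $\CP^2$ has a fixed point by the Lefschetz theorem, so $M=\widetilde M$.

In case (2), suppose that $\pi_1(M)$ is infinite. Then $\widetilde M$ is noncompact, has infinite volume, and has Ricci curvature bounded below, which contradicts Theorem~\ref{thm:open}. Hence $\pi_1(M)$ is finite. As $\pi\sqrt{3/5}>\pi/\sqrt2$, part (1) shows that $\widetilde M$ is homeomorphic to $S^4$. Finally, the order of $\pi_1(M)$ divides $\chi(\widetilde M)=2$.
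\end{proof}

\end{document}
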